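\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\FM}{{\mathfrak{M}}}
\newcommand{\ve}{{\mathbf e}}
\newcommand{\vf}{{\mathbf f}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
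\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Endz}{{\mathcal{E}nd_0}}

\begin{document}
\title[The period--index problem]{The period--index problem for hyper-K\"ahler varieties via Fourier--Mukai kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the period--index conjecture up to a constant factor for topologically trivial Brauer classes on hyper-K\"ahler varieties of $K3^{[n]}$, generalized Kummer, and OG10 type. The constant depends only on the deformation type, so the conjecture itself holds for all periods prime to a fixed integer. The twisted complexes behind this bound come from a single Fourier--Mukai equivalence together with de Jong's theorem on surfaces. We also obtain Huybrechts' sharper bound for squarefree periods away from finitely many primes, in every Picard rank.
\end{abstract}

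\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties in this paper are complex, and hyper-K\"ahler \emph{varieties} are nonsingular and projective. The period $\per(\alpha)$ of a Brauer class $\alpha$ on a nonsingular variety is its order. The index $\ind(\alpha)$ is the degree of the division algebra representing $\alpha$ at the generic point. These two integers have the same prime factors, and the period divides the index. The period--index conjecture \cite{CT} asks for a bound in the other direction.

\begin{conj}[Period--index conjecture]\label{conj}
If $X$ is a nonsingular projective variety and $\alpha \in \Br(X)$, then
\[
\ind(\alpha) \mid \per(\alpha)^{\dim X-1}.
\]
\end{conj}

Our main result gives this exponent, uniformly in the variety and at every prime, for three of the four known kinds of hyper-K\"ahler varieties. Recall that $\alpha$ is \emph{topologically trivial} if its image in $H^3(X,\BZ)$ is zero. This is automatic in $K3^{[n]}$-type, and whenever $\per(\alpha)$ is prime to the torsion of $H^3(X,\BZ)$.

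\begin{thm}\label{thm0.2}
Fix one of the deformation types $K3^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG}10$, of dimension $2n \geq 4$. There is an integer $N>0$ such that
\[
\ind(\alpha) \mid N\cdot \per(\alpha)^{2n-1}
\]
for every variety $X$ of this type and every topologically trivial $\alpha \in \Br(X)$. Moreover, Conjecture \ref{conj} holds for every $\alpha \in \Br(X)$ of period prime to $N$.
\end{thm}

Conjecture \ref{conj} is a theorem of de Jong \cite{dJ} for surfaces, and of Hotchkiss--Perry \cite{HP} for abelian threefolds. For hyper-K\"ahler varieties, Huybrechts \cite{H24} proposed the smaller exponent $n = \frac12 \dim X$. He proved it, away from finitely many primes, in the presence of a Lagrangian fibration. In $K3^{[n]}$-type, Hotchkiss--Maulik--Shen--Yin--Zhang \cite{HMSYZ} used Markman's hyperholomorphic bundles to obtain the exponent $2n$, and the exponent $n$ for most classes when the Picard rank is at least $2$. Bottini--Huybrechts \cite{BH} obtained the exponent $n$ for non-special classes in $K3^{[n]}$-type and any Picard rank, and showed that it cannot be lowered. These results exclude a set of primes depending on $X$. In Theorem \ref{thm0.2} neither the degree nor the Picard lattice of $X$ plays a role.

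The same construction yields Huybrechts' exponent in the following cases.

\begin{thm}\label{thm0.3}
Let $X$ be as above, and let $\alpha \in \Br(X)$ have period prime to $N$ and to the discriminant of $\Pic(X)$. If $\per(\alpha)$ is squarefree, or if $X$ has Picard rank $\geq 2$, then
\[
\ind(\alpha) \mid \per(\alpha)^n.
\]
Equality holds if $\per(\alpha)$ is squarefree and $X$ is very general in its polarized moduli space.
\end{thm}

The deformation type enters only through the existence of one derived equivalence.

\begin{thm}\label{thm0.4}
Consider a deformation type of hyper-K\"ahler manifolds of dimension $2n\geq 4$ with $n$ or $b_2$ odd. Assume that it contains varieties $X_0, Y_0$ of Picard rank $\geq 3$ and that some vector bundle $\CU$ on $Y_0 \times X_0$ induces an equivalence $D^b(Y_0) \simeq D^b(X_0)$. Then Theorems \ref{thm0.2} and \ref{thm0.3} hold for this deformation type.
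\end{thm}

Theorems \ref{thm0.2} and \ref{thm0.3} follow from Theorem \ref{thm0.4} and Proposition \ref{exist}.

These results fall short of the full conjectures. We do not remove the factor $N$, we do not treat OG6, and in Picard rank $1$ we do not reach the exponent $n$ for all prime powers. Remark \ref{left} describes the prime powers that are missed.

\section{Deformations of Fourier--Mukai kernels}

Fix a deformation type of dimension $2n \geq 4$ with $n$ or $b_2$ odd. Let $\Lambda$ be its Beauville--Bogomolov--Fujiki lattice, and write $q(x) = (x,x)$. We fix a connected component $\FM$ of the moduli space of marked manifolds, and we use markings and parallel transport to identify cohomology groups without further comment. The stabilizer $\Gamma \subset O(\Lambda)$ of $\FM$ has finite index \cite{BL}. We put $\Lambda_p = \Lambda \otimes \BZ_p$ and denote by $v_p$ the $p$-adic valuation.

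\subsection{Brauer classes}\label{brauer}
Let $Z$ be a nonsingular projective variety. A class $\beta \in H^2(Z,\BQ)$ defines a Brauer class $[\beta]$ by exponentiation. The topologically trivial classes of period dividing $d$ are the classes $[B/d]$ with $B$ integral.

The index of $\alpha$ generates the group of ranks of $\alpha$-twisted perfect complexes; see \cite{Lieblich}. It is the product of the indices of the primary parts of $\alpha$. Hence
\[
i_p(Z,\beta) := v_p(\ind [\beta])
\]
depends only on $\beta$ modulo $H^2(Z,\BZ_p)$, and it is defined for all $\beta \in H^2(Z,\BQ_p)$. Taking tensor products and duals gives
\begin{equation}\label{subadd}
i_p(Z,\beta-\beta') \leq i_p(Z,\beta)+i_p(Z,\beta').
\end{equation}

We use the twisted Chern character $\ch^\beta$ of \cite[Section 1]{HSt}. For a $[\beta]$-twisted bundle $\CV$, the class $\ch^\beta(\CV)$ is the Chern character of a topological vector bundle, and $\exp(-\beta)\ch^\beta(\CV)$ is a sum of Hodge classes. It is compatible with pullback and tensor product, and $\ch^0=\ch$.

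The \emph{slope} of a vector bundle $\CV$ is $\mu = c_1(\CV)/\rk(\CV)$, and we put $\kappa(\CV) = \exp(-\mu)\ch(\CV)$. Suppose that $\BP(\CV)$ deforms to a small deformation $Z'$ of $Z$. Lifting its transition functions to the special linear group, we obtain a $[\mu]$-twisted bundle $\CV'$ on $Z'$ with
\begin{equation}\label{twisted}
\ch^{\mu}(\CV') = \ch(\CV).
\end{equation}

\subsection{The extended Mukai lattice}
For $X$ of our deformation type, set
\[
\widetilde{H}(X) = \BQ \ve \oplus H^2(X,\BQ) \oplus \BQ \vf.
\]
Here $\ve,\vf$ are isotropic and orthogonal to $H^2(X,\BQ)$, and $(\ve,\vf)=-1$. Each $x \in H^2(X,\BQ)$ defines an isometry
\[
E_x:\quad \ve \mapsto \ve + x + \tfrac12 q(x)\vf, \quad y \mapsto y + (x,y)\vf, \quad \vf \mapsto \vf.
\]
The subalgebra $SH(X) \subset H^*(X,\BQ)$ generated by $H^2$ embeds in $\mathrm{Sym}^n \widetilde{H}(X)$, with $1 \mapsto \ve^n/n!$. For $u \in \widetilde{H}(X)$, let $\langle u \rangle \in SH(X)$ be the orthogonal projection of $u^n/n!$. We have $\langle \ve \rangle = 1$ and
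\begin{equation}\label{lead}
\langle a\ve + y + b\vf \rangle = a^n + a^{n-1}y + (\text{degree} \geq 4), \qquad \langle E_x u\rangle = \exp(x) \langle u \rangle.
\end{equation}
The class of a point is $c\langle \vf \rangle$ for a constant $c \in \BQ^\times$. The coefficient of $t$ in $\langle \vf + ty\rangle$ is a fixed nonzero multiple of the class $y^\vee \in H^{4n-2}(X,\BQ)$ representing the functional $(y,-)$. See \cite[Section 3]{Taelman} for these facts.

\begin{thm}[\cite{NW, Beckmann, Taelman}]\label{llv}
\leavevmode
\begin{enumerate}
\item[(a)] There are positive rational numbers $r$ and $c'$, depending only on the deformation type, such that the orthogonal projection of $\td_X^{1/2}$ to $SH(X)$ is $\langle \ve + r\vf\rangle$, and
\[
\int_X \exp(x)\td_X^{1/2} = \frac{c'}{n!}\left(r + \frac{q(x)}{2}\right)^n, \quad x \in H^2(X,\BQ).
\]
\item[(b)] Let $\Phi: D^b(Y) \to D^b(X)$ be an equivalence between varieties of this type. Its action $\Phi^H$ on Mukai vectors commutes with the projections to $SH$. There are a Hodge isometry $\phi: \widetilde{H}(Y) \to \widetilde{H}(X)$ and a sign such that $\Phi^H\langle u \rangle = \pm \langle \phi u\rangle$ for all $u$.
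\end{enumerate}
\end{thm}

Part (a) is in \cite{NW} and \cite[Section 3]{Beckmann}. Part (b) is in \cite[Section 4]{Taelman}; it is the only place where we use the parity assumption.

\begin{lem}\label{shape}
Let a vector bundle $\CE$ on $Y \times X$, of slope $\mu_Y + \mu_X$, induce an equivalence as in Theorem \ref{llv}(b). Then $\phi = E_{\mu_X} \circ \phi_0 \circ E_{\mu_Y}$, where
\[
\phi_0(\vf) = s\ve, \quad \phi_0(\ve) = s^{-1}\vf, \quad s \in \BQ^\times,
\]
and $\phi_0$ restricts to a Hodge isometry $\psi: H^2(Y,\BQ) \to H^2(X,\BQ)$. The K\"unneth component of $\kappa(\CE)$ in $H^2(Y) \otimes H^2(X)$ is a nonzero multiple of $\psi$. For $x \in X$ we have
\begin{equation}\label{fiber}
\ch(\CE|_{Y \times x}) = \rk(\CE)\exp(\mu_Y) \td_Y^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
Define $\phi_0$ by the stated factorization. It corresponds to the correspondence $\kappa(\CE)\td_{Y\times X}^{1/2}$, which sends the class of a point to a class with nonzero $H^0$-component and zero $H^2$-component. By \eqref{lead}, the isotropic vector $\phi_0(\vf)$ is a nonzero multiple of $\ve$. The inverse equivalence has kernel $\CE^\vee[2n]$, so the same holds for $\phi_0^{-1}(\vf)$. This gives the form of $\phi_0$.

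The correspondence sends $\langle \vf + ty\rangle$ to $\pm\langle s\ve + t\psi(y)\rangle$. Comparing coefficients of $t$, it sends $y^\vee$ to a fixed nonzero multiple of $\psi(y)$. This identifies the K\"unneth component. Finally, the Mukai vector of $\CE^\vee|_{Y \times x}$ is the image of the point class under the inverse equivalence. It is therefore a multiple of $\langle E_{-\mu_Y}\ve\rangle = \exp(-\mu_Y)$, which proves \eqref{fiber}.
\end{proof}

\subsection{Locally free kernels}
We first check the hypothesis of Theorem \ref{thm0.4}. The parity assumption holds in all three cases, since $b_2 = 23$ for $K3^{[n]}$, $b_2=7$ for $\mathrm{Kum}_n$, and $n=5$ for OG10.

\begin{prop}\label{exist}
The types $K3^{[n]}$, $\mathrm{Kum}_n$, and $\mathrm{OG}10$ each admit a triple $(Y_0,X_0,\CU)$ as in Theorem \ref{thm0.4}.
\end{prop}

\begin{proof}
For $K3^{[n]}$ and OG10 we use the following result. There are a rational isometry $\psi$ and a projectively hyperholomorphic bundle on a product of two varieties of the given type, such that every $X$ in a component of the marked moduli space has a partner $Y$ of the same type with these properties:
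\begin{itemize}
\item $\psi: H^2(Y,\BQ) \to H^2(X,\BQ)$ is a Hodge isometry;
\item the bundle deforms along twistor paths to a twisted vector bundle on $Y \times X$;
\item if $X$ and $Y$ are projective, this twisted bundle induces an equivalence of twisted derived categories.
\end{itemize}
For $K3^{[n]}$ this is due to Markman \cite{Markman} and Kapustka--Kapustka \cite{KK}; we use the formulation in \cite[Section 1]{MSYZ}. For OG10 it is due to Hartlieb--Shah \cite[Theorem 5.8, Corollary 5.9 and its proof]{HSh}.

Let $R$ be the rank. The class of the projective bundle in $H^2(Y\times X,\BZ/R)$ is constant along the deformation; lift it to an integral class $a_Y+a_X$. After adding suitable multiples of $R$, the classes $\psi(a_Y)$ and $a_X$ span a negative definite plane. By the surjectivity of the period map, we can choose $X$ so that this plane, and a rational class of positive norm orthogonal to it, are of type $(1,1)$. Then $X$ and $Y$ are projective \cite{H99} of Picard rank $\geq 3$, and the twist is trivial.

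For $\mathrm{Kum}_n$, let $A$ be a product of two elliptic curves, so that $K=K_n(A)$ has Picard rank $\geq 3$. Let $T \subset A^{n+1}$ be the kernel of the sum map, and let $G = \mathfrak{S}_{n+1}$. The isospectral scheme $I \subset K \times T$ is finite and flat over $K$. Its structure sheaf is the kernel of an equivalence $D^b(K) \simeq D^b_G(T)$ \cite{BKR, Haiman, Meachan}, and hence also of an equivalence in the opposite direction.

Conjugate tensor product with an ample $G$-linearized line bundle on $\widehat{T}$ by the Poincar\'e transform. Up to shift, the resulting autoequivalence of $D^b(T)$ has a locally free kernel $\CV$ which is linearized for the diagonal action of $G$. It thus induces an autoequivalence of $D^b_G(T)$ \cite{Ploog}. The composition of these three equivalences is an autoequivalence of $D^b(K)$. Its kernel is obtained by pulling $\CV$ back to $I \times I$, pushing forward to $K \times K$, and taking $G$-invariants. This is a vector bundle.
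\end{proof}

Next, every locally free kernel deforms, by a dimension count. No stability is required.

\begin{lem}\label{deform}
Let $\CE$ and $\psi$ be as in Lemma \ref{shape}. There is a holomorphic map of germs $\Def(X) \to \Def(Y)$, $X' \mapsto Y'$, such that $\BP(\CE)$ extends over the family $Y' \times X'$. The isometry $\psi$ remains Hodge. The same holds with $X$ and $Y$ exchanged.
\end{lem}

\begin{proof}
Convolution with $\CE$ is an equivalence taking $\CO_\Delta$ to $\CE$. Hence
\[
\dim \Ext^2(\CE,\CE) = h^2(\CO_Y) + h^1(T_Y) + h^0(\wedge^2 T_Y) = b_2.
\]
As $h^2(\CO_{Y\times X}) = 2$, the traceless part $H^2(\Endz \CE)$ has dimension $b_2-2 = h^1(T_Y)$.

Deformations of $\BP(\CE)$ over the smooth germ $\Def(Y) \times \Def(X)$ are parametrized by the zeros of a holomorphic Kuranishi map
\[
\Def(Y) \times \Def(X) \times H^1(\Endz \CE) \to H^2(\Endz \CE).
\]
Its derivative along $\Def(Y)$ is $\tau \mapsto \tau \lrcorner\, \mathrm{at}_0$, where $\mathrm{at}_0$ is the traceless Atiyah class. The degree $4$ part $\kappa_2$ of $\kappa(\CE)$ is a multiple of $\mathrm{tr}(\mathrm{at}_0^2)$. So $\tau \lrcorner\, \mathrm{at}_0=0$ implies $\tau \lrcorner\, \kappa_2 = 0$.

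Let $\sigma_Y,\sigma_X$ be the symplectic forms. By Lemma \ref{shape}, the component of $\tau \lrcorner\, \kappa_2$ in $H^{1,1}(Y) \otimes H^{0,2}(X)$ is a nonzero multiple of $(\tau \lrcorner\, \sigma_Y) \otimes \overline{\sigma}_X$. It vanishes only for $\tau=0$. The derivative is therefore injective, hence bijective, and the implicit function theorem gives the desired map. The class $\kappa_2$ is a characteristic class of the projective bundle, so it remains Hodge, and so does $\psi$.
\end{proof}

\subsection{Propagation of index bounds}
Lemma \ref{deform} is local on $\FM$. The following proposition makes this sufficient. The density argument in its proof is a variant of \cite{AV}. Bounding the index by deformation and specialization follows \cite{dJ, HP}.

\begin{prop}\label{spread}
Assume $b_2 \geq 5$. Let $\beta \in \Lambda_\BQ$, and let $U \subset \FM$ be a nonempty open set. If $i_p(X',\beta) \leq l$ for every projective $X' \in U$, then $i_p(X,\beta) \leq l$ for every projective $X \in \FM$.
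\end{prop}

\begin{proof}
Choose $D>0$ with $D\beta \in \Lambda$. Let $\Gamma' \subset \Gamma$ be the subgroup acting trivially on $\Lambda/D\Lambda$. Changing a marking by an element of $\Gamma'$ does not change the Brauer class $[\beta]$. Let $h \in \Lambda$ be a primitive ample class on $X$. The locus $\FM_h \subset \FM$ where $h$ is ample is connected \cite[Section 7]{Torelli}.

We claim that $U$ meets $\FM_{\gamma h}$ for some $\gamma \in \Gamma'$. Take a nonzero real class $w_0$ on the boundary of the positive cone of a member of $U$. Every class of positive norm close enough to $w_0$ lies in the positive cone of some nearby member of $U$. Since $b_2\geq5$, rational isotropic vectors are dense in the real isotropic cone. Choose one, $w$, close to $w_0$ and with $(w,h) \neq 0$. As $w^\perp/w$ is indefinite, there is a rational $z \in w^\perp$ with $q(z)(w,h)<0$. For all sufficiently divisible integers $t$, the isometry
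\[
\gamma_t(x) = x + t(x,w)z - t(x,z)w - \tfrac12 t^2 q(z)(x,w)w
\]
lies in $\Gamma'$. The vector $t^{-2}\gamma_t(h)$ tends to a positive multiple of $w$. So for large $t$ the class $\gamma_t(h)$ lies in the positive cone of a member of $U$. We may take this member to have Picard rank $1$, and then $\gamma_t(h)$ is ample on it \cite{H99}. This proves the claim. After translating $U$, we may assume that it meets $\FM_h$.

By Matsusaka's theorem, a fixed multiple of $h$ embeds all members of $\FM_h$ in the same projective space. Such embedded varieties $X'$, together with a class in $H^2(X',\BZ/D)$, are parametrized by a finite \'etale cover of a nonsingular open subset of a Hilbert scheme. As $\FM_h$ is connected, the pairs $(X',D\beta)$ with $X' \in \FM_h$ lie in a single connected component $S$. On a nonempty analytic open subset of $S$, the index has valuation $\leq l$. This subset contains very general points, so the same bound holds on the geometric generic fiber.

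Finally, \'etale locally on $S$, these Brauer classes come from a class on the total space. A twisted coherent sheaf on the geometric generic fiber extends flatly over a discrete valuation ring centered at any given point of $S$, and its rank is preserved. Hence the index on each fiber divides the index on the geometric generic fiber.
\end{proof}

\subsection{Proof strategy}
Let $\Phi$ be the equivalence induced by $\CU$. A sufficiently ample line bundle $L$ gives two vector bundles, namely
\[
\CG = \Phi(L) \quad \text{and} \quad \CE = \text{the kernel of } \Phi \circ (-\otimes L) \circ \Phi^{-1}[-2n].
\]
Both deform as twisted bundles, and the twists are given by their slopes. After a small deformation of $\CU$, the class $c_1(L)$ can be prescribed $p$-adically. This lets us prescribe the $p$-primary part of the twist. Selecting a kernel arithmetically to realize a given Brauer class is an idea of Maulik--Shen--Yin--Zhang \cite{MSYZ}, and it was applied to the period--index problem in \cite{HMSYZ}.

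For a typical class of period $d$, the rank of $\CE$ only gives the bound $d^{2n}$. We gain a factor of $d$ by applying the deformed kernel to twisted bundles on \emph{surfaces}, where de Jong's theorem provides bundles of rank $d$. We choose surfaces representing a polynomial in Chern classes. Their intersection numbers are then independent of the polarization, and this makes Theorem \ref{thm0.2} uniform.

The bundles $\CG$ are rigid, and they are analogues of those studied in $K3^{[n]}$-type by O'Grady \cite{OG} and Markman \cite{Markman2}. They give the bound $d^n$ under a quadratic residue condition, which leads to Theorem \ref{thm0.3}.

\section{Proof of Theorem \ref{thm0.4}}

We fix $(Y_0,X_0,\CU)$ as in the theorem, with $X_0 \in \FM$. Note that $b_2 \geq 5$. We write $\Lambda' = H^2(Y_0,\BZ)$. Let $\mu' + \mu$ be the slope of $\CU$, with $\mu' \in \Lambda'_\BQ$ and $\mu \in \Lambda_\BQ$. Let $\phi_0$, $s$, and $\psi: \Lambda'_\BQ \to \Lambda_\BQ$ be given by Lemma \ref{shape}.

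Some positive multiple of the degree $4n-4$ part of $\td^{1/2}$ is an integral polynomial $\zeta$ in the Chern classes. By Theorem \ref{llv}(a), on every manifold of our type we have
\begin{equation}\label{zeta}
\int \zeta \cdot x^2 = C q(x), \quad x \in H^2(-,\BQ),
\end{equation}
for a fixed $C \in \BQ^\times$.

Choose an integer $m>0$ with the following properties:
\begin{itemize}
\item it is divisible by $6$, by the discriminant of $\Lambda$, and by the order of the torsion of $H^3(X_0,\BZ)$;
\item it is divisible by the numerators and denominators of $c,c',r,s,C$;
\item $m\mu$, $m\mu'$, $m\psi$, and $m\psi^{-1}$ are integral.
\end{itemize}

\subsection{Line bundles}

\begin{lem}\label{line}
Let $p$ be a prime, let $\lambda_0 \in \Lambda' \otimes \BZ_p$, and let $M>0$. There is a small deformation $(Y_1,X_1,\CU_1)$ of $(Y_0,X_0,\CU)$ such that $X_1$ and $Y_1$ are projective, $\CU_1$ is an untwisted vector bundle inducing an equivalence, and $Y_1$ has an ample class $\lambda \equiv \lambda_0 \bmod p^M$.
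\end{lem}

\begin{proof}
Let $W \subset \Pic(Y_0)_\BQ$ be spanned by $\mu'$ and $\psi^{-1}(\mu)$. Let $S \subset \Def(Y_0)$ be the smooth germ on which $W$ stays of type $(1,1)$. Lemma \ref{deform} extends $X_0$ and $\BP(\CU)$ over $S$. Since $\psi$ stays Hodge, so does $c_1(\CU)$, and $\det \CU$ extends as well. The map $\mathrm{GL} \to \mathrm{PGL} \times \mathbb{G}_m$ is finite \'etale, so $\CU$ itself extends.

The extension still induces an equivalence on nearby projective fibers. Indeed, the relative convolution of $\CU$ with $\CU^\vee[2n]$ maps to the structure sheaf of the relative diagonal by the trace. This map is an isomorphism on the central fiber, hence near it by properness. The functor is thus fully faithful, and it is an equivalence because the canonical bundles are trivial.

As $Y_0$ has Picard rank $\geq 3$, it has an ample class $A \notin W$. Choose $\lambda_1 \in \Lambda'$ congruent to $\lambda_0$, and put $\lambda = \lambda_1 + tp^M A$. As $t \to \infty$, the subspace $W + \BQ\lambda$ converges to $W + \BQ A$. For large $t$, there is therefore a point $Y_1 \in S$ near the origin at which $\lambda$ is of type $(1,1)$. There $\lambda$ is K\"ahler, because its direction is close to that of $A$. So $Y_1$ is projective. The class $\psi(\lambda)$ is Hodge of positive norm, so $X_1$ is projective too \cite{H99}.
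\end{proof}

Let $L$ be the line bundle with class $\lambda$, and let $\Phi$ be the equivalence induced by $\CU_1$. Replacing $\lambda$ by $(1+tp^M)\lambda$ with $t \gg 0$, we may assume by Serre vanishing that
\[
\CG := R\mathrm{pr}_{X_1*}(\CU_1 \otimes L), \qquad
\CE := R\mathrm{pr}_{X_1\times X_1*}(\CU_1^\vee \otimes L \otimes \CU_1)
\]
are vector bundles on $X_1$ and $X_1 \times X_1$ respectively. In the second formula, the tensor product is taken on $X_1 \times Y_1 \times X_1$. We have $\CG=\Phi(L)$, and $\CE$ is the kernel of the equivalence $\Phi \circ (-\otimes L) \circ \Phi^{-1}[-2n]$.

\begin{lem}\label{numerics}
\leavevmode
\begin{enumerate}
\item[(a)] Put $y = \psi(\lambda+\mu')$ and $t = r + q(y)/2$. Then $\CG$ has rank $|st|^n$ and slope $\mu + y/(st)$.
\item[(b)] Put
\begin{equation}\label{xi}
\xi = \frac{2\psi(\lambda)}{s\, q(\lambda)}.
\end{equation}
Then $\CE$ has rank $R = |c|\,(2/q(\xi))^n$. Its slope is $\xi - \mu$ on the first factor and $\xi + \mu$ on the second.
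\end{enumerate}
\end{lem}

\begin{proof}
Projection to $SH$ does not change the components in $H^0$ and $H^2$. So ranks and slopes can be read off from \eqref{lead}. By Theorem \ref{llv}, the Mukai vector of $\CG$ projects to $\pm\langle u \rangle$ with
\[
u = E_\mu \phi_0 E_{\mu'+\lambda}(\ve + r\vf) = E_\mu\left(st\,\ve + y + s^{-1}\vf\right).
\]
This proves (a).

The equivalence with kernel $\CE$ acts by $E_\mu \phi_0 E_\lambda \phi_0^{-1} E_{-\mu}$. It sends $\vf$ to
\[
E_\mu\left(\tfrac12 s^2 q(\lambda)\,\ve + s\psi(\lambda) + \vf\right).
\]
Since $s^2q(\lambda)/2 = 2/q(\xi)$, we obtain the rank, and the slope on the second factor. The inverse equivalence has kernel $\CE^\vee[2n]$ and is obtained by replacing $\lambda$ with $-\lambda$. So $\CE^\vee$ has slope $\mu - \xi$ on the first factor.
\end{proof}

\begin{prop}\label{rigid}
Let $p \nmid m$ and $k \geq 1$. Let $B \in \Lambda$ be such that $-2r\,q(B)$ is a nonzero square modulo $p$. Then
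\[
i_p(X,B/p^k) \leq nk
\]
for every projective $X \in \FM$.
\end{prop}

\begin{proof}
By Hensel's lemma, there is a unit $u \in \BZ_p$ with
\[
p^k u = r + \tfrac12 s^2 q(B) u^2.
\]
Put $\lambda_0 = \psi^{-1}(suB) - \mu'$, which is $p$-integral. At $\lambda_0$, the quantities in Lemma \ref{numerics}(a) are $y = suB$ and $t = p^ku$. Apply Lemma \ref{line} with $M$ large. Then $v_p(\rk \CG) = nk$, and the slope $\beta$ of $\CG$ is congruent to $B/p^k$ modulo $\Lambda_p$.

The space $\Ext^2(\CG,\CG) = H^2(Y_1,\CO)$ has dimension $1$, so $H^2(\Endz \CG) = 0$. Hence $\BP(\CG)$ extends to every small deformation $X'$ of $X_1$. For projective $X'$ this gives $i_p(X',\beta) \leq nk$, and we conclude by Proposition \ref{spread}.
\end{proof}

\subsection{Twisted bundles on surfaces}
We turn to the kernel $\CE$ and keep the notation of Lemma \ref{numerics}(b).

\begin{lem}\label{surface}
Put $\nu = \xi - \mu$, and let $D>0$ be an integer with $D\nu \in \Lambda$. For every projective small deformation $X'$ of $X_1$, the index of $[\xi+\mu] \in \Br(X')$ divides both $R$ and $12\,RDC\,q(\nu)$.
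\end{lem}

\begin{proof}
Lemma \ref{deform} gives a small deformation $Y'$ of the first factor and a twisted bundle $\CE'$ on $Y' \times X'$, with twists $[\nu]$ and $[\xi+\mu]$. The manifold $Y'$ is projective, since $H^2(Y',\BQ)$ and $H^2(X',\BQ)$ are Hodge isometric.

Let $J \subset \BZ$ be the ideal generated by the index of $[\xi+\mu]$. Restricting $\CE'$ to a point of $Y'$ shows that $R \in J$. More generally, let $g: Z \to Y'$ be a morphism from a nonsingular projective variety, and let $\CS$ be a $[-g^*\nu]$-twisted bundle on $Z$. The derived pushforward of $\CS \otimes (g \times \mathrm{id})^*\CE'$ to $X'$ is a $[\xi+\mu]$-twisted perfect complex. By \eqref{twisted}, \eqref{fiber}, and Riemann--Roch, its rank is
\begin{equation}\label{RR}
R\int_Z \ch^{-\nu}(\CS)\, \exp(\nu)\, \td_{Y'}^{-1/2}\, \td_Z \in J,
\end{equation}
where we omit $g^*$ from the notation.

If $Z$ is a curve, its Brauer group vanishes and we can take $\CS$ of rank $1$. Then \eqref{RR} is congruent to $R\int_Z \nu$ modulo $R\BZ$. Hence
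\begin{equation}\label{curves}
R\,(\gamma \cdot \nu) \in J \quad \text{for every algebraic $1$-cycle $\gamma$ on $Y'$.}
\end{equation}

Now let $Z$ be a surface. The period of $[-g^*\nu]$ divides $D$. De Jong's theorem \cite{dJ} states that period and index agree on $Z$, so we can take $\CS$ of rank $D$. Let $V$ be a topological bundle with $\ch(V) = \ch^{-\nu}(\CS)$. The class
\[
\ell := c_1(V) + D\nu
\]
is integral and of type $(1,1)$, so it is the class of a divisor on $Z$. The integral in \eqref{RR} equals
\[
\int_Z \ch(V)\td_Z + \int_Z \left( c_1(V)\nu + \frac{D}{2}\nu^2 + \frac{D\nu \cdot c_1(Z)}{2} - \frac{D\, c_2(Y')}{24}\right).
\]
The first term is an integer, and $D\nu$ is integral. So this expression is congruent to
\[
\int_Z \ell \cdot \nu - \frac{D}{2}\int_Z \nu^2 \quad \text{modulo } \tfrac{1}{24}\BZ.
\]
Multiply by $24R$, and use $R \in J$ together with \eqref{curves} for $\gamma = g_*\ell$. We find
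\[
12\,RD \int_Z \nu^2 \in J.
\]

The class $\zeta$ on the projective variety $Y'$ is an integral combination of classes of surfaces. Apply the last relation to their resolutions and add up. By \eqref{zeta}, we obtain $12\,RDC\,q(\nu) \in J$.
\end{proof}

Call $\xi_0 \in \Lambda \otimes \BQ_p$ \emph{admissible} if $q(\xi_0) \neq 0$ and $\xi_0/q(\xi_0) \in m^2\Lambda_p$.

\begin{prop}\label{main}
Let $p$ be any prime, and let $\xi_0 \in p^{-k}\Lambda_p$ be admissible, with $k \geq 0$. Then for every projective $X \in \FM$ we have
\[
i_p(X,\xi_0+\mu) \leq k - (n-1)\,v_p(q(\xi_0)) + (n+6)\,v_p(m).
\]
In particular, $i_p(X,\xi_0+\mu) \leq (2n-1)k + (n+6)\,v_p(m)$.
\end{prop}

\begin{proof}
Put $\lambda_0 = 2\psi^{-1}(\xi_0)/(s\,q(\xi_0))$. It is $p$-integral by admissibility, and formula \eqref{xi} sends it to $\xi_0$. Apply Lemma \ref{line} with $M$ large. We obtain a kernel $\CE$ with
\[
\xi \equiv \xi_0 \bmod \Lambda_p, \qquad v_p(q(\xi)) = v_p(q(\xi_0)).
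\]
Choose $D$ such that $D\xi$ and $D\mu$ are integral and $v_p(D) = k+v_p(m)$. Then $mD(q(\nu) - q(\xi))$ is an integer. By Lemma \ref{surface}, the index of $[\xi+\mu]$ on any projective small deformation of $X_1$ therefore divides
\[
12\,mRDC\,q(\xi) = 12 \cdot 2^n\, m\,|c|\,C\,D\, q(\xi)^{1-n}.
\]
The valuation of this number is at most the first bound in the statement. Proposition \ref{spread} extends the bound to every projective $X \in \FM$. The second bound follows from $v_p(q(\xi_0)) \geq -2k$.
\end{proof}

\subsection{End of proof}
Let $X \in \FM$ be projective, and let $\alpha \in \Br(X)$ be topologically trivial. We may assume that $\alpha$ has period $p^k$ with $k \geq 1$. Then $\alpha = [B/p^k]$ for some $B \in \Lambda$, and no such $B$ is divisible by $p$.

\medskip
\noindent\emph{Primes not dividing $m$.} Put $j = \min(k,v_p(q(B)))$. The lattice $\Lambda_p$ is unimodular, so there is $z \in \Lambda$ with $p \nmid (B,z)$. If $v_p(q(B))>k$, we replace $B$ by $B+p^kz$. In all cases we then have $v_p(q(B)) = j \leq k$, so $B/p^k$ is admissible. Since $\mu \in \Lambda_p$, Proposition \ref{main} gives
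\begin{equation}\label{good}
v_p(\ind \alpha) \leq (2n-1)k - (n-1)j.
\end{equation}

\medskip
\noindent\emph{Primes dividing $m$.} Here we correct $\alpha$ by a class of bounded period.

\begin{lem}\label{difference}
There is an integer $a \geq 0$, depending only on $p$, $m$, and $\Lambda$, with the following property. For every $\beta \in \Lambda \otimes \BQ_p$, there is $z \in p^{-a}\Lambda_p$ such that $z$ and $\beta+z$ are both admissible.
\end{lem}

\begin{proof}
Fix a basis of $\Lambda_p$, and let $|\cdot|$ be the associated sup norm. For a polynomial $P$ on $\Lambda_p$, let $\|P\|$ be the largest absolute value of its coefficients. On polynomials of degree $\leq 4$, this norm is equivalent to $\max_{x\in \Lambda_p}|P(x)|$. Consider
\[
P_1(x) = q(\beta+p^{-a}x), \qquad P_2(x) = q(p^{-a}x).
\]
We have $\|P_1P_2\| = \|P_1\|\|P_2\|$ by Gauss's lemma, and $|P_i(x)| \leq \|P_i\|$ on $\Lambda_p$. So there is $x \in \Lambda_p$ with $|P_i(x)| \geq \delta\|P_i\|$ for $i=1,2$, where $\delta>0$ is independent of $a$ and $\beta$.

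Since $q$ is nondegenerate, the linear and quadratic terms of $P_1,P_2$ give
\[
\|P_1\| \geq \delta' p^a \max(|\beta|,p^a), \qquad \|P_2\| \geq \delta' p^{2a},
\]
with $\delta'>0$ again independent of $a$ and $\beta$. Put $z = p^{-a}x$. Both $z/q(z)$ and $(\beta+z)/q(\beta+z)$ have norm at most $(\delta\delta'p^a)^{-1}$. For $a$ large, this is at most the $p$-adic absolute value of $m^2$.
\end{proof}

Apply the lemma to $\beta = B/p^k$, and write $\beta = (\beta+z+\mu) - (z+\mu)$. By \eqref{subadd} and Proposition \ref{main}, we have
\begin{equation}\label{bad}
v_p(\ind \alpha) \leq (2n-1)k + a_p, \qquad a_p := 2(2n-1)a + 2(n+6)v_p(m).
\end{equation}
Put $N = \prod_{p \mid m} p^{a_p}$, which is a multiple of $m$. The bounds \eqref{good} and \eqref{bad} prove the first assertion of Theorem \ref{thm0.2}. A class of period prime to $N$ is topologically trivial and has index prime to $N$. This proves the second assertion.

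\medskip
\noindent\emph{The exponent $n$.} Assume that $p$ divides neither $N$ nor the discriminant of $\Pic(X)$. Choose $h \in \Pic(X)$ with $p \nmid q(h)$. If $X$ has Picard rank $\geq 2$, we choose $h$ so that $-2r\,q(h)$ is a square modulo $p$. This is possible because a nondegenerate form of rank $\geq 2$ over $\mathbb{F}_p$ represents every nonzero value.

Adding a multiple of $h$ to $B$ does not change $\alpha$, so we may assume $(B,h) \equiv 0 \bmod p$. There are three cases.
\begin{enumerate}
\item[(i)] Suppose $p \nmid q(B)$. The affine conic $q(B)+b^2q(h) = -2ru^2$ in the variables $b,u$ has at least $p-1 \geq 4$ points over $\mathbb{F}_p$. At most two of them have $u=0$. So Proposition \ref{rigid} applies to $B+bh$ for some $b$.
\item[(ii)] Suppose $p \mid q(B)$ and $-2r\,q(h)$ is a square modulo $p$. Then Proposition \ref{rigid} applies to $B+h$.
\item[(iii)] Suppose $p \mid q(B)$ and $k=1$. Then $j=1$, and \eqref{good} gives $v_p(\ind\alpha) \leq n$.
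\end{enumerate}
In each case $\ind(\alpha) \mid p^{nk}$. These cases cover the hypotheses of Theorem \ref{thm0.3}.

\medskip
\noindent\emph{The lower bound.} It remains to prove the equality in Theorem \ref{thm0.3}. Lower bounds of this kind are due to Bottini--Huybrechts \cite{BH}; we include an argument that works for our set of primes.

Let $(X,h)$ be very general, and put $T = h^\perp \subset \Lambda$. The Hodge group of $T_\BQ$ is $SO(T_\BQ)$. As $p \nmid q(h)$, we may take $B \in T$. Put $\beta = B/p^k$, and let $\CF$ be an $\alpha$-twisted perfect complex. The polynomial
\[
P(x) = \int_X \ch^\beta(\CF)\exp(x)\td_X
\]
takes integer values on $T$, so it maps $T\otimes\BZ_p$ to $\BZ_p$. Since $\exp(-\beta)\ch^\beta(\CF)$ is Hodge, $P(x)$ is an $SO(T_\BQ)$-invariant polynomial in $\beta+x$. It is thus a polynomial in $q(\beta+x)$ of degree $\leq n$. By Theorem \ref{llv}(a), the coefficient in degree $n$ is $c'\rk(\CF)/(2^n n!)$.

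The lattice $T \otimes \BZ_p$ is unimodular of rank $\geq 3$, so it contains an isotropic vector $z$ with $(z,B)=1$. We have $q(\beta+tz) = q(\beta)+2t/p^k$. The $n$-th finite difference of $t \mapsto P(tz)$ is therefore $c'\rk(\CF)/p^{nk}$, and it lies in $\BZ_p$. As $c'$ is a $p$-adic unit, $p^{nk}$ divides $\rk(\CF)$. This completes the proof of Theorem \ref{thm0.4}. \qed

\begin{rmk}\label{left}
Let $\Pic(X) = \BZ h$ and $p \nmid Nq(h)$. Let $\alpha = [B/p^k]$ have period $p^k$, with $(B,h)=0$. Cases (i)--(iii) and the lower bound give $\ind(\alpha) \mid p^{nk}$, with equality for very general $X$, unless all of the following hold: $k \geq 2$, $p \mid q(B)$, and $-2r\,q(h)$ is not a square modulo $p$. In that case we only have the bound \eqref{good}. The constant $r$ equals $(n+3)/4$ for $K3^{[n]}$ and OG10, and $(n+1)/4$ for $\mathrm{Kum}_n$ \cite{Beckmann}.
\end{rmk}

\end{document}
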